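\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qn}[1]{\lVert #1\rVert_{\mathrm{qry}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Quantum Query Complexity of Symmetric Functions\\ with Bounded Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

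\begin{document}
\maketitle

\begin{abstract}
The quantum query complexity of symmetric functions of bits has been understood since the late 1990s. Over a large alphabet, the symmetric functions include the collision problem, element distinctness and $k$-distinctness, and tight bounds have been found for one family of problems at a time. Is there a single formula behind these bounds?

We give such a formula for inputs in which each value occurs at most $B$ times, where $B$ is any constant. For every partial function of such inputs that is invariant under permutations of the positions and of the alphabet, we determine the bounded-error quantum query complexity up to a factor depending only on $B$. The formula is explicit. It covers all complexities from $N^{1/3}$ to $N$, where $N$ is the input length, and holds for every alphabet of size at least $2N$. One algorithm is optimal for all of these functions: it estimates the number of $j$-wise collisions and the number of values that occur exactly $j$ times. As a special case, for $t+\Delta$ up to a small multiple of $N$, distinguishing at most $t$ from at least $t+\Delta$ collisions of size $k$ takes $\Theta\big(N\,((t+\Delta)/(N\Delta^2))^{2^{k-2}/(2^k-1)}\big)$ queries. The recent tight lower bounds for $k$-distinctness and for testing $k$-collision-freeness are two extreme cases.
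\end{abstract}

\section{Introduction}

We begin with two questions. In a string of length $N$, there are $t$ values that occur three times each, and possibly one value that occurs exactly twice. All other values occur once. How many quantum queries does it take to decide whether the pair is there? And how many does it take to detect one triple among $t$ pairs? The answers are $\Theta(N^{2/3}+\sqrt{Nt})$ and $\Theta(N^{2/3}+N^{4/7}t^{1/7})$. We obtain both from a formula that applies to every question of this kind.

\begin{definition}
Let $f\in\Sigma^N$. We call the elements of $\Sigma$ \emph{labels}. A \emph{block} of $f$ is a nonempty set $f^{-1}(y)$ together with its label $y$. The string is \emph{$B$-bounded} if all its blocks have size at most $B$. Its \emph{histogram} is $h=(h_1,\dots,h_B)$, where $h_m$ is the number of blocks of size $m$. Its number of \emph{$j$-collisions} is
\[
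c_j(h)=\sum_{m=j}^B\binom mj h_m .
\]
A partial Boolean function on $B$-bounded strings is \emph{symmetric} if its domain and its value depend only on the histogram.
\end{definition}

We write $Q(F)$ for the quantum query complexity of $F$ with error $1/3$. Throughout, $B\ge2$ is fixed. Constants hidden in $O$, $\Theta$, $\lesssim$ and $\asymp$ depend only on $B$.

For strings of bits, the Hamming weight plays the role of the histogram. Beals et al.~\cite{BBCMW} determined $Q$ for all total symmetric functions of bits, and the gap version of counting is also understood.

\begin{theorem}[Nayak and Wu~\cite{NW}; Brassard et al.~\cite{BHMT}]\label{thm:nw}
For integers $t\ge0$ and $\Delta\ge1$ with $t+\Delta\le N/2$, distinguishing Hamming weight at most $t$ from Hamming weight at least $t+\Delta$ takes $\Theta(\sqrt{N(t+\Delta)}/\Delta)$ quantum queries.
\end{theorem}

Large alphabets have proved much harder, even when multiplicities are bounded. The collision problem has complexity $\Theta(N^{1/3})$~\cite{BHT,AS}, and element distinctness has complexity $\Theta(N^{2/3})$~\cite{Amb,AS}. Belovs's 2012 algorithm for $k$-distinctness~\cite{Bel12} was shown to be optimal only this year~\cite{Bel26}. Ambainis, Kokainis and Vihrovs~\cite{AKV} then found an elementary proof of that lower bound, and they list inputs with prescribed multiplicities among the open directions. To our knowledge, no general formula was known even for distinguishing two given histograms with $B=3$.

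\subsection{Our Contributions}

We determine $Q(F)$ for every symmetric $F$ on $B$-bounded strings. The answer is expressed through a measure of how different two histograms look to an algorithm that makes $q$ queries.

\begin{definition}\label{def:phi}
Let $a,b$ be histograms of $B$-bounded strings of length $N$, and let $q>0$. For $1\le j\le B$ put
\[
n_j=\max\{a_j,b_j,1\},\qquad s_j=\max_{m\ge j}n_m,\qquad
E_j=\frac q{\sqrt{Nn_j}},\qquad \eps_j=\frac q{\sqrt{Ns_j}} .
\]
Let $r_0=1$ and $r_j=\min\{r_{j-1},\sqrt{\eps_jr_{j-1}}\}$. Define
\begin{equation}\label{eq:phi}
\Phi_q(a,b)=\sum_{j=2}^B|c_j(a)-c_j(b)|\,\eps_jr_{j-1}
+\sum_{j=2}^B|a_j-b_j|\,\min\{E_jr_{j-1},\,\eps_j^2\}.
\end{equation}
For $a\ne b$, let $q^*(a,b)$ be the value of $q$ for which $\Phi_q(a,b)=1$.
\end{definition}

The sequence $\eps_j$ is nondecreasing in $j$, and $r_j$ is nonincreasing. The function $\Phi_q$ is continuous in $q$ and satisfies
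\begin{equation}\label{eq:scaling}
\Phi_{\lambda q}(a,b)\ge\lambda\,\Phi_q(a,b)\qquad\text{for }\lambda\ge1 .
\end{equation}
We have $\Phi_q\lesssim q$. We also have $\Phi_N\ge1$ for $a\ne b$, since $c_1=N$ and $c_2,\dots,c_B$ together determine the histogram. So $q^*$ is well defined, and $1\lesssim q^*\le N$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $|\Sigma|\ge2N$, and let $F$ be a nonconstant symmetric partial function on $B$-bounded strings in $\Sigma^N$. Then
\[
Q(F)=\Theta\Big(\max_{F(a)=0,\;F(b)=1}q^*(a,b)\Big).
\]
\end{theorem}

The two sums in~\eqref{eq:phi} correspond to two tests: counting $j$-collisions, and counting blocks of size exactly $j$. The theorem says that no other strategy gains more than a constant factor.

One can solve for $q^*$ in closed form. Without the minimum, the recursion for $r_i$ gives $\prod_{\ell\le i}\eps_\ell^{2^{\ell-i-1}}$. Once this sequence starts to increase it keeps increasing, so $r_j$ is its minimum over $0\le i\le j$. Setting each term of~\eqref{eq:phi} equal to $1$ gives
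\begin{equation}\label{eq:closed}
q^*(a,b)\asymp\sqrt N\,\min_{2\le j\le B}\min\left\{
V_j\Big(\frac{\sqrt{s_j}}{|c_j(a)-c_j(b)|}\Big),\;
V_j\Big(\frac{\sqrt{n_j}}{|a_j-b_j|}\Big)+\sqrt{\frac{s_j}{|a_j-b_j|}}\right\},
\end{equation}
where division by zero gives $\infty$ and
\[
V_j(z)=\max_{0\le i<j}\Big(z^{2^i}\prod_{\ell=1}^is_\ell^{2^{\ell-2}}\Big)^{1/(2^{i+1}-1)} .
\]

\begin{example}
Return to the opening questions, with $1\le t\le N/4$. For a pair among triples, $a=(N-3t,0,t)$ and $b=(N-3t-2,1,t)$. The best test counts blocks of size $2$, and it costs $\sqrt N\,(V_2(1)+\sqrt t)\asymp N^{2/3}+\sqrt{Nt}$. For a triple among pairs, $a=(N-2t,t,0)$ and $b=(N-2t-3,t,1)$. The best test counts $3$-collisions, and it costs $\sqrt N\,V_3(1)\asymp N^{2/3}+N^{4/7}t^{1/7}$.
\end{example}

We record two consequences. In both, the inputs are $B$-bounded, $|\Sigma|\ge2N$, and $c>0$ is a small constant depending on $B$.

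\begin{corollary}\label{cor:count}
Let $2\le k\le B$, and let $t\ge0$ and $\Delta\ge1$ be integers with $t+\Delta\le cN$. Distinguishing $c_k\le t$ from $c_k\ge t+\Delta$ has quantum query complexity
\[
\Theta\left(N\Big(\frac{t+\Delta}{N\Delta^2}\Big)^{2^{k-2}/(2^k-1)}\right).
\]
\end{corollary}

\begin{corollary}\label{cor:distinct}
Let $1\le\Delta\le cN$ be an integer. For the worst $D$, distinguishing at most $D$ from at least $D+\Delta$ distinct labels has quantum query complexity $\Theta\big(N\Delta^{-2^{B-1}/(2^B-1)}\big)$.
\end{corollary}

Putting $k=1$ in the expression of Corollary~\ref{cor:count} gives the expression of Theorem~\ref{thm:nw}. The case $t=0$, $\Delta=1$ is $k$-distinctness, and the case $t=0$, $\Delta=\Theta(N)$ is testing $k$-collision-freeness.

\paragraph{Discussion and Related Work.}
The closest general result is the quantum moment matching method of Kayal, Magniez, Sen and Szab\'o~\cite{KMSS}, which adapts the classical method of Raskhodnikova et al.~\cite{RRSS}. They draw multiplicities independently from one of two fixed distributions whose first $k-1$ moments agree, and fill about half of the string with singletons. They prove that $\Omega(N^{(2^{k-1}-1)/(2^k-1)})$ queries are needed to tell the two cases apart, which matches the tester of Apers et al.~\cite{AMSS}. Theorem~\ref{thm:main} applies to exactly prescribed histograms. Their entries may have any orders of magnitude, singletons may be absent, and the moments may differ by any amounts. It is tight for every pair, including those of complexity above $\sqrt N$, where the second sum in~\eqref{eq:phi} can dominate. On the other hand, \cite{KMSS} works with an alphabet of size $N$ and has a second bound that allows growing multiplicities. We do not cover these cases.

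Belovs~\cite{Bel26} and Ambainis et al.~\cite{AKV} prove the case $t=0$, $\Delta=1$ of the lower bound in Corollary~\ref{cor:count}. A tight bound for estimating frequency moments of bounded strings to constant relative error is reported in~\cite[Section~10.33.33]{Senge}. Belovs and Lee~\cite{BL} gave a $k$-distinctness algorithm that uses prior knowledge of the histogram. For the search problem of \emph{finding} a collision, tight bounds are known for random inputs~\cite{LZ}, for $k$-to-one inputs~\cite{PW}, and for inputs of arbitrary bounded type~\cite{PHD}. Classically, Valiant~\cite{Val} showed that one canonical tester is nearly optimal for a broad class of symmetric properties of distributions. Like his tester, our algorithm answers according to any input that is consistent with its estimates.

\paragraph{Open problem: Growing multiplicities.}
Our constants deteriorate quickly with $B$. It remains to find a formula, even up to polylogarithmic factors, for symmetric functions with no bound on the multiplicities. We also count only queries, and we do not know whether our algorithm can be made time-efficient.

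\subsection{Technical Overview}

\paragraph{Upper Bound.}
Informally, $r_j^2$ is the fraction of all $j$-collisions that the algorithm keeps in memory. We represent this memory by a Gaussian kernel $K(f,g)=\exp(-\norm{\Xi(f)-\Xi(g)}^2/2)$, where $\Xi(f)$ lists the collisions of $f$ with weight $r_j$ on those of size $j$. By the state generation theorem of Lee et al.~\cite{LMRSS}, it is enough to factor certain matrices through the positions where $f$ and $g$ differ. We charge a collision of $f$ that is missing from $g$ to its first position at which the two strings differ. To do so we must check that the earlier positions form a smaller collision in $g$. A derivative of $K$ performs this check at cost $1/r_{j-1}$, and this gives the recursion for $r_j$. Storing collisions level by level is the strategy of~\cite{BL,Bel12}. The kernel lets us count as well as detect, and lets us choose each weight from earlier estimates.

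\paragraph{Lower Bound.}
We walk from $a$ to $b$ by small moves. The basic move adds $(-1)^{j-i}\binom ji$ blocks of size $i$ for each $i\le j$. It changes $c_j$ and no other collision count. Alternating binomial weights are used to match moments in the same way by Eden et al.~\cite{EHNRT}, and Kayal et al.~\cite{KMSS} also interpolate between their instances and bound finite differences along the way. To first order, the effect of the move is the $j$th finite difference of the acceptance probability with respect to the size of one planted block. We bound it through finite differences of the algorithm's states. This technique is due to Ambainis et al.~\cite{AKV}, and the resulting recursion has the same form as those in~\cite{LZ,Bel26}.

Arguments of this kind hide a planted block among many other blocks of the same size. In an arbitrary histogram there may be no such blocks. Our main observation is that the planted block can be hidden among \emph{larger} blocks instead. If we enlarge it by random positions and average the resulting states, then the errors caused by different positions are orthogonal, and the averaged state stays close to the original one. The same observation shows that two planted blocks interact only at second order, which justifies the first-order calculation. Finally, for block sizes that are very rare we use a different move. It accounts for the second sum in~\eqref{eq:phi}.

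\section{Histogram Estimation}\label{sec:upper}

This section proves the upper bound, which holds for every finite alphabet. We write $c_j(f)$ and $h_j(f)$ for the counts of a string $f$.

Algorithm~\ref{alg} maintains a set $\cD$ of candidate inputs. The call $\textsc{Estimate}(u)$ takes a real function $u$ on $\cD$ and returns a number $\hat u$. If the input $f$ lies in $\cD$, then $|\hat u-u(f)|\le C$ with probability at least $1-1/(9B)$, where $C$ depends only on $B$. The call then deletes from $\cD$ every $g$ with $|\hat u-u(g)|>C$. If $\cD$ becomes empty, the algorithm stops. We show below how to implement each call.

\begin{algorithm}[ht]
$\cD\leftarrow$ all $B$-bounded strings; \quad $\hat r_0\leftarrow1$\\
\For{$j=1,\dots,B$}{
$\mu_j\leftarrow q\hat r_{j-1}/\sqrt N$\\
$\hat c_j\leftarrow\mu_j^{-2}\big(C+\textsc{Estimate}\big((1+\mu_j^2c_j)^{1/2}\big)\big)^2$\label{ln:one}\\
$\hat\eps_j\leftarrow q/\sqrt{N\hat c_j}$; \quad $\hat r_j\leftarrow\min\{\hat r_{j-1},\sqrt{\hat\eps_j\hat r_{j-1}}\}$; \quad $\nu_j\leftarrow\min\{\mu_j,\hat\eps_j\}$\\
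$\hat h_j\leftarrow\nu_j^{-2}\big(C+\textsc{Estimate}\big((1+\nu_j^2h_j)^{1/2}\big)\big)^2$\label{ln:two}\\
$\lambda_j\leftarrow\min\{\hat\eps_j^2,\ \mu_j\hat h_j^{-1/2}\}$; \quad call $\textsc{Estimate}(\lambda_jh_j)$\label{ln:three}
}
\Return{$\cD$}
\caption{$\textsc{EstimateHistogram}(q)$}\label{alg}
\end{algorithm}

After lines~\ref{ln:one} and~\ref{ln:two} respectively, every $g\in\cD$ satisfies
\begin{equation}\label{eq:hats}
c_j(g)\le\hat c_j\lesssim c_j(g)+\mu_j^{-2},\qquad
h_j(g)\le\hat h_j\lesssim h_j(g)+\nu_j^{-2}.
\end{equation}

\begin{theorem}\label{thm:upper}
Algorithm~\ref{alg} can be implemented with $O(1+q)$ queries. With probability at least $2/3$, the returned set contains the input. In every run, the histograms $a,b$ of any two strings in the returned set satisfy $\Phi_q(a,b)\lesssim1$.
\end{theorem}

We need one known result and three lemmas. For a matrix $M$ indexed by $\cD\times\cD$, let $\qn M$ be the infimum of
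\[
\max_f\Big(\sum_x\norm{\alpha_{f,x}}^2\Big)^{1/2}\cdot\max_g\Big(\sum_x\norm{\beta_{g,x}}^2\Big)^{1/2}
\]
over all families of vectors with $M(f,g)=\sum_{x:f(x)\ne g(x)}\ip{\alpha_{f,x}}{\beta_{g,x}}$. We call the two sums of squares the \emph{row weight} of $f$ and the \emph{column weight} of $g$. This is the filtered $\gamma_2$ norm of~\cite{LMRSS}. It is a norm on matrices with zero diagonal, and it is invariant under transposition.

Let $\gamma_2(L)$ be the infimum of $\max_f\norm{\alpha_f}\cdot\max_g\norm{\beta_g}$ over all factorizations $L(f,g)=\ip{\alpha_f}{\beta_g}$. For the entrywise product $\circ$, taking tensor products gives $\qn{M\circ L}\le\qn M\,\gamma_2(L)$ and $\gamma_2(L\circ L')\le\gamma_2(L)\gamma_2(L')$. We write $\one$ for the all-ones matrix.

\begin{theorem}[Lee, Mittal, Reichardt, \v Spalek and Szegedy~\cite{LMRSS}]\label{thm:lmrss}
Let $(\sigma_f)_{f\in\cD}$ be unit vectors with Gram matrix $G$, and let $\eta>0$. There is a quantum algorithm with $O_\eta(1+\qn{\one-G})$ queries that, on every input $f\in\cD$, prepares a state within distance $\eta$ of $\sigma_f\otimes|0\rangle$.
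\end{theorem}

\begin{lemma}\label{lem:gauss}
Let $\Xi\colon\cD\to\mathbb R^I$ with $I$ finite, let $\theta>0$, and put $K_\theta(f,g)=\exp(-\theta\norm{\Xi(f)-\Xi(g)}^2/2)$. There are unit vectors $\Psi_f$, and vectors $\Psi_{f,\iota}$ of norm $\theta^{-1/2}$ for $\iota\in I$, such that
\[
\ip{\Psi_f}{\Psi_g}=K_\theta(f,g),\qquad
\ip{\Psi_{f,\iota}}{\Psi_g}=K_\theta(f,g)\big(\Xi_\iota(g)-\Xi_\iota(f)\big).
\]
\end{lemma}
\begin{proof}
Work in $L^2$ of a standard Gaussian vector $\omega\in\mathbb R^I$. Take $\Psi_f(\omega)=\exp(\mathrm i\sqrt\theta\,\ip\omega{\Xi(f)})$ and $\Psi_{f,\iota}=\mathrm i\theta^{-1/2}\omega_\iota\Psi_f$. Now use $\Ex\,e^{\mathrm i\ip\omega z}=e^{-\norm z^2/2}$ and $\Ex\,\omega_\iota e^{\mathrm i\ip\omega z}=\mathrm iz_\iota e^{-\norm z^2/2}$.
\end{proof}

\begin{lemma}\label{lem:estimate}
Let $K$ be a real Gram matrix of unit vectors with $\qn{\one-K}\lesssim q$. Let $z\colon\cD\to[0,\infty)$, and let $M$ satisfy
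\[
K(f,g)\,(z(f)-z(g))=M(f,g)-M(g,f).
\]
Then $\textsc{Estimate}(u)$ can be implemented with $O(1+q)$ queries in each of the following cases.
\begin{enumerate}[(a)]
\item $u=\lambda z$ and $\qn M\lesssim q/\lambda$.
\item $u=\sqrt{1+\mu^2z}$ and $M(f,g)=\sqrt{z(f)}\,M'(f,g)$, where $\qn{M'}\lesssim q/\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s=u(f)-u(g)$, and regard functions of $s$ as matrices. Let $\sigma_f$ be the tensor product of a vector realizing $K$ and the function $\tau\mapsto(4/\pi)^{1/4}e^{-2(\tau-u(f))^2}$ in $L^2(\mathbb R)$. These vectors have Gram matrix $K\circ e^{-s^2}$. Measuring $\tau$ gives a Gaussian with mean $u(f)$ and variance $1/8$. We have $\one-K\circ e^{-s^2}=(\one-K)+K\circ(1-e^{-s^2})$. By Theorem~\ref{thm:lmrss} with a small constant $\eta$, it therefore suffices to show that $\qn{K\circ(1-e^{-s^2})}\lesssim q$.

Let $w(s)=\int_0^1se^{-\theta s^2}\,d\theta$, so that $w$ is odd and $s\,w(s)=1-e^{-s^2}$. Lemma~\ref{lem:gauss} with $\Xi=\sqrt2\,u$ gives $\gamma_2(se^{-\theta s^2})\le(2\theta)^{-1/2}$ and $\gamma_2(1-e^{-s^2})\le2$. Hence $\gamma_2(w(s))\le\sqrt2$. In case (a) we have $K\circ(1-e^{-s^2})=\lambda(M-M^{\mathsf T})\circ w(s)$, which proves the claim.

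In case (b) we have $s=\mu^2(z(f)-z(g))/(u(f)+u(g))$. Therefore $K\circ(1-e^{-s^2})=L+L^{\mathsf T}$, where
\[
L(f,g)=\frac{\mu^2M(f,g)\,w(s)}{u(f)+u(g)}
=\mu M'(f,g)\cdot\frac{\mu\sqrt{z(f)}}{u(f)}\cdot\frac12\left(w(s)+\frac{1-e^{-s^2}}{u(f)+u(g)}\right).
\]
The middle factor depends only on $f$ and is at most $1$. Since $u\ge1$, the matrix $1/(u(f)+u(g))=\int_0^\infty e^{-\theta u(f)}e^{-\theta u(g)}\,d\theta$ has $\gamma_2$ norm at most $1/2$. So the last factor has bounded $\gamma_2$ norm, and $\qn L\lesssim q$.
\end{proof}

\begin{lemma}\label{lem:calls}
Each call to $\textsc{Estimate}$ in Algorithm~\ref{alg} can be implemented with $O(1+q)$ queries.
\end{lemma}
\begin{proof}
Consider iteration $j$. For $y\in\Sigma$ and $T\subseteq[N]$, let $\chi_{y,T}(f)$ indicate that $f$ equals $y$ on all of $T$. In particular $\chi_{y,\emptyset}=1$. Let $\chi^*_{y,T}(f)$ indicate that $f^{-1}(y)=T$. Let $\Xi(f)$ have the coordinates
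\[
\hat r_{|T|}\,\chi_{y,T}(f)\quad(|T|<j)
\qquad\text{and}\qquad
\sqrt\lambda\,\chi^*_{y,T}(f)\quad(|T|=j),
\]
where $\lambda=0$ in lines~\ref{ln:one} and~\ref{ln:two}, and $\lambda=\lambda_j$ in line~\ref{ln:three}. Let $K_\theta$, for $0<\theta\le1$, be the kernel of Lemma~\ref{lem:gauss}. We apply Lemma~\ref{lem:estimate} with $K=K_1$.

\emph{Collisions that are lost.}
For $1\le i\le j$, let $X_i(f,g)$ count the pairs $(y,T)$ with $|T|=i$, $\chi_{y,T}(f)=1$ and $\chi_{y,T}(g)=0$. Charge each pair to the first position of $T$ at which $g$ differs from $y$. With $T_{<x}=\{x'\in T:x'<x\}$, this gives
\[
X_i(f,g)=\sum_{x:f(x)\ne g(x)}\ \sum_{\substack{T\ni x,\ |T|=i\\ \chi_{f(x),T}(f)=1}}\chi_{f(x),T_{<x}}(g).
\]
For each term, let $\iota=(f(x),T_{<x})$ and $\ell=|T_{<x}|\le i-1$. Since $\chi_\iota(f)=1$, Lemma~\ref{lem:gauss} gives
\[
K_\theta(f,g)\,\chi_\iota(g)=\ip{\Psi_f+\Psi_{f,\iota}/\hat r_\ell}{\Psi_g}.
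\]
The left vector has norm at most $2/(\sqrt\theta\,\hat r_{i-1})$. Each $x$ has $O(1)$ terms, and at most $i\,c_i(f)$ positions have any. Hence
\begin{equation}\label{eq:X}
K_\theta\circ X_i\text{ has a factorization with row weights }O\Big(\frac{c_i(f)}{\theta\,\hat r_{i-1}^2}\Big)\text{ and column weights }N.
\end{equation}
Let $X^*(f,g)$ count only those pairs in $X_j(f,g)$ that are blocks of $f$. The same construction gives~\eqref{eq:X} for $X^*$, with $i=j$ and with $h_j(f)$ in place of $c_j(f)$.

\emph{Blocks that grow.}
Let $Y(f,g)$ count the blocks of $f$ of size $j$ that are properly contained in the block of $g$ with the same label. If $W_x$ is the block of $g$ that contains $x$, then
\[
Y(f,g)=\sum_{x:f(x)\ne g(x)}\ \sum_{\substack{T\subseteq W_x\setminus\{x\}\\|T|=j}}\frac{\chi^*_{g(x),T}(f)}{|W_x|-j}.
\]
Only $O(c_j(g))$ positions have any terms. We factor $Y$ in two ways. First, we may let $\alpha_{f,x}$ be the vector of all $\chi^*_{y,T}(f)$ with $|T|=j$. This shows that
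\begin{equation}\label{eq:Y1}
Y\text{ has a factorization with row weights }Nh_j(f)\text{ and column weights }O(c_j(g)).
\end{equation}
Second, suppose that $\lambda>0$. Each $\iota=(g(x),T)$ in the sum has $\chi^*_\iota(g)=0$, so $K_\theta(f,g)\chi^*_\iota(f)=\lambda^{-1/2}\ip{\Psi_f}{\Psi_{g,\iota}}$. This factors $K_\theta\circ Y$ with row weights $N$ and column weights $O(c_j(g)/(\theta\lambda))$. So in line~\ref{ln:three}, by~\eqref{eq:hats} and the definition of $\lambda_j$,
\begin{equation}\label{eq:Y2}
\qn{K_\theta\circ(X^*+Y)}\lesssim\frac q{\sqrt\theta}\left(\frac{\hat h_j^{1/2}}{\mu_j}+\frac1{\hat\eps_j\sqrt{\lambda_j}}\right)\le\frac{2q}{\sqrt\theta\,\lambda_j}.
\end{equation}

\emph{The kernel.}
The matrix $X^*+Y$ counts the blocks of $f$ of size $j$ that are not blocks of $g$. Hence $\norm{\Xi(f)-\Xi(g)}^2=Z(f,g)+Z(g,f)$, where $Z=\sum_{1\le i<j}\hat r_i^2X_i+\lambda(X^*+Y)$. It follows that
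\[
\one-K_1=\frac12\int_0^1K_\theta\circ(Z+Z^{\mathsf T})\,d\theta .
\]
For $i<j$, we combine~\eqref{eq:X}, \eqref{eq:hats} and $\hat r_i^2\le\hat\eps_i\hat r_{i-1}$ to get
\[
\hat r_i^2\,\qn{K_\theta\circ X_i}\lesssim\frac{\hat r_i^2\sqrt{N\hat c_i}}{\sqrt\theta\,\hat r_{i-1}}\le\frac q{\sqrt\theta}.
\]
The remaining term of $Z$ is zero or is covered by~\eqref{eq:Y2}. Integrating gives $\qn{\one-K_1}\lesssim q$.

\emph{The three calls.}
In line~\ref{ln:one}, apply Lemma~\ref{lem:estimate}(b) with $z=c_j$ and $M=K_1\circ X_j$. By~\eqref{eq:X}, $\qn{M'}\lesssim\sqrt N/\hat r_{j-1}=q/\mu_j$. In line~\ref{ln:two}, apply it with $z=h_j$ and $M=K_1\circ(X^*+Y)$. By~\eqref{eq:X} for $X^*$, by~\eqref{eq:Y1}, and since $\gamma_2(K_1)\le1$, we have $\qn{M'}\lesssim q/\mu_j+\sqrt{N\hat c_j}\le2q/\nu_j$. In line~\ref{ln:three}, apply Lemma~\ref{lem:estimate}(a) with $z=h_j$ and $M=K_1\circ(X^*+Y)$, using~\eqref{eq:Y2}.
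\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are $3B$ calls, so Lemma~\ref{lem:calls} and a union bound give the first two claims.

Let $a,b$ be histograms of strings in the returned set, and put $\bar c_j=c_j(a)+c_j(b)$. Note that $\bar c_j\lesssim s_j$. Let $k$ be the first index with $\mu_k^2\bar c_k\le1$, or $k=B+1$ if there is none. For $j<k$, \eqref{eq:hats} gives $\hat c_j\lesssim\bar c_j\lesssim s_j$, so $\hat\eps_j\gtrsim\eps_j$. By induction, $\hat r_j\gtrsim r_j$ for $j<k$. Thus $\mu_j\gtrsim qr_{j-1}/\sqrt N$ for $j\le\min\{k,B\}$.

For $j\ge k$, both terms of~\eqref{eq:phi} with index $j$ are $O(qr_{j-1}\sqrt{\bar c_j/N})$. Since $r_{j-1}\le r_{k-1}$ and $\bar c_j\lesssim\bar c_k$, they are $O(\mu_k\sqrt{\bar c_k})=O(1)$.

Now let $j<k$. The two values of $(1+\mu_j^2c_j)^{1/2}$ differ by at most $2C$. Hence
\[
\mu_j^2\,|c_j(a)-c_j(b)|\lesssim1+\mu_j\sqrt{\bar c_j}\lesssim\mu_j\sqrt{s_j},
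\]
and so $|c_j(a)-c_j(b)|\,\eps_jr_{j-1}\lesssim1$. From line~\ref{ln:three} and~\eqref{eq:hats},
\[
|a_j-b_j|\lesssim\frac1{\lambda_j}
\lesssim\frac1{\hat\eps_j^2}+\frac{\sqrt{n_j}+\mu_j^{-1}+\hat\eps_j^{-1}}{\mu_j}
\lesssim\frac1{\hat\eps_j^2}+\frac{\sqrt{n_j}}{\mu_j}+\frac1{\mu_j^2}.
\]
The last term can be dropped, because $|a_j-b_j|\le n_j$ and $\min\{n_j,\mu_j^{-2}\}\le\sqrt{n_j}/\mu_j$. This gives $|a_j-b_j|\min\{E_jr_{j-1},\eps_j^2\}\lesssim1$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

Let $|\Sigma|\ge2N$, and fix a quantum algorithm that makes $q\ge1$ queries. Let $A(h)$ be its acceptance probability on a uniformly random string with histogram $h$.

\begin{theorem}\label{thm:lower}
For all histograms $a,b$ of $B$-bounded strings of length $N$,
\[
|A(a)-A(b)|\lesssim\Phi_q(a,b)+\sqrt{q/N}.
\]
\end{theorem}

We may assume that $N$ is large in terms of $B$ and that $q\le N/B$, since otherwise the bound is trivial.

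The proof uses one operation. Call $\kappa$ a \emph{reservoir size} of $h$ if $h_\kappa\ge N/(4B^2)$. To \emph{plant} a block of size $i$, we take one position from each of $i$ blocks of size $\kappa$ and give these positions a common new label. This adds
\[
\pi_i=\be_i+i\,(\be_{\kappa-1}-\be_\kappa)
\]
to the histogram, where $\be_1,\dots,\be_B$ are the unit vectors and $\be_0=0$. For a function $p$ on $\{0,\dots,B\}$, we write $p[\,\cdots]$ for its divided differences, and
\[
\nabla^jp=\sum_{i=0}^j(-1)^{j-i}\binom ji\,p(i)=j!\;p[0,\dots,j].
\]

\begin{lemma}[Planting]\label{lem:plant}
Let $h$ be a histogram with reservoir size $\kappa$, and let $p(i)=A(h+\pi_i)$. Put
\[
E^h_m=\frac q{\sqrt{N(h_m+1)}},\qquad
\eps^h_j=\min_{m\ge j}E^h_m,\qquad
d_0=1,\qquad d_j=\sqrt{\eps^h_jd_{j-1}}+\eps^h_j .
\]
Then, for $1\le i,i'\le B$ and $0\le j<m\le B$,
\begin{enumerate}[(a)]
\item $|p(i)-p(0)|\lesssim\eps^h_i$,
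\item $|p[0,1,\dots,j,m]|\lesssim E^h_m\,d_j$,
\item $|A(h+\pi_i+\pi_{i'})-A(h+\pi_i)-A(h+\pi_{i'})+A(h)|\lesssim\eps^h_i\eps^h_{i'}$.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:plant}. Here we draw two consequences and derive the theorem. First,
\begin{equation}\label{eq:nabla}
|\nabla^jp|\lesssim\eps^h_j\,(d_{j-1}+d_j)\qquad(1\le j\le B).
\end{equation}
To see this, choose $m\ge j$ with $E^h_m=\eps^h_j$. If $m=j$, apply (b) directly. If $m>j$, apply it to both terms of $p[0,\dots,j]=p[0,\dots,j-1,m]-(m-j)\,p[0,\dots,j,m]$.

Second, let $i_1,\dots,i_L$ be a list of $L=O(1)$ sizes, and suppose that $h_\kappa\ge N/(3B^2)$. Then
\begin{equation}\label{eq:linear}
A\Big(h+\sum_\ell\pi_{i_\ell}\Big)-A(h)
=\sum_\ell\big(p(i_\ell)-p(0)\big)+O\Big(\sum_{\ell<\ell'}\eps^h_{i_\ell}\eps^h_{i_{\ell'}}\Big).
\end{equation}
Indeed, the error telescopes into one second difference as in (c) for each pair $\ell<\ell'$. Each is taken at a histogram within distance $O(1)$ of $h$, whose parameters agree with those of $h$ up to constant factors.

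\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $\Phi=\Phi_q(a,b)$.

\emph{Step 1: Common and rare sizes.}
Call $j$ \emph{stable} if $|c_j(a)-c_j(b)|\le s_j/2$. We have $\max\{c_j(a),c_j(b),1\}\ge s_j$. So if $j$ is stable, then $c_j+1\ge s_j/2$ on the whole segment from $a$ to $b$. Every histogram $h$ within distance $O(1)$ of this segment then has $\max_{m\ge j}(h_m+1)\gtrsim s_j$. That is,
\begin{equation}\label{eq:stable}
\eps^h_j\lesssim\eps_j\qquad\text{if $j$ is stable.}
\end{equation}
If $j$ is not stable, then $j\ge2$, and the first sum in~\eqref{eq:phi} gives
\begin{equation}\label{eq:unstable}
|a_m-b_m|\,E_m\,r_{j-1}\le s_j\eps_jr_{j-1}\le2\Phi\qquad\text{for all }m\ge j.
\end{equation}

Let $J$ be the least $j$ that is not stable or has $\eps_j>r_{j-1}$, and let $J=B+1$ if there is none. Since $s_1\ge N/B^2$, we have $\eps_1\le Bq/N\le1$, and so $J\ge2$. Call the sizes below $J$ \emph{common} and the others \emph{rare}. For common $j$ we have $r_j=\sqrt{\eps_jr_{j-1}}$. Using~\eqref{eq:stable} and induction, we get
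\begin{equation}\label{eq:common}
\eps_j\le r_j\le r_{j-1}\quad\text{and}\quad d_j\lesssim r_j\qquad(1\le j<J)
\end{equation}
at every histogram within distance $O(1)$ of the segment.

\emph{Step 2: Moves.}
Define the integer vectors
\[
M_j=\sum_{i=1}^j(-1)^{j-i}\binom ji\be_i\quad(1\le j<J),\qquad
M_m=\be_m-\sum_{j=1}^{J-1}\binom mjM_j\quad(J\le m\le B).
\]
Use as coordinates the linear forms $z_j=c_j$ for common $j$ and $z_m(h)=h_m$ for rare $m$. They determine a vector uniquely. We have $z_k(M_{k'})=1$ if $k=k'$, and $z_k(M_{k'})=0$ otherwise. Since $c_1(a)=c_1(b)$,
\[
b-a=\sum_{k=2}^B\delta_kM_k,\qquad\text{where }\delta_k=z_k(b)-z_k(a).
\]
As $\tau$ goes from $0$ to $1$, follow the point $a+\sum_k\operatorname{sgn}(\delta_k)\lfloor\tau|\delta_k|\rfloor M_k$, making one move at a time. This path uses $\pm M_k$ exactly $|\delta_k|$ times and stays within distance $O(1)$ of the segment. Its rare entries change monotonically and remain nonnegative. Its common entries are at least $-O(1)$.

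\emph{Step 3: Padding.}
Let $\kappa_a$ and $\kappa_b$ be the most frequent block sizes of $a$ and $b$, so that $a_{\kappa_a},b_{\kappa_b}\ge N/B^2$. Use the reservoir size $\kappa=\kappa_a$ for $\tau\le1/2$, and $\kappa=\kappa_b$ for $\tau\ge1/2$. For a large constant $C'$, shift each half of the path by the vector $\Pi_\kappa=C'\sum_{1\le i<J}\pi_i$. The shifted points are histograms. They have at least $N/(2B^2)-O(1)$ blocks of size $\kappa$. They also have at least $C'/2$ blocks of each common size, and of size $\kappa-1$ if $\kappa>1$.

Let $h^\circ$ be the point of the path at $\tau=1/2$. We join $a$ to $a+\Pi_{\kappa_a}$ and $b$ to $b+\Pi_{\kappa_b}$. We join both $h^\circ+\Pi_{\kappa_a}$ and $h^\circ+\Pi_{\kappa_b}$ to $h^\circ+\Pi_{\kappa_a}+\Pi_{\kappa_b}$. Each of these four links plants $O(1)$ blocks of common sizes $i$. By Lemma~\ref{lem:plant}(a), \eqref{eq:stable} and~\eqref{eq:common}, each planting changes $A$ by $O(\eps_i)$, and
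\[
\eps_i\le r_1=\sqrt{\eps_1}\lesssim\sqrt{q/N}.
\]
It remains to show that the moves along the shifted path change $A$ by $O(\Phi)$ in total.

\emph{Step 4: The cost of a move.}
Consider two consecutive shifted points, $h'$ and $h'+M_k$, in either order. Write $M_k=M^+-M^-$, where $M^+$ and $M^-$ are nonnegative and have disjoint supports. The vector $M^-$ is supported on common sizes. So, for $C'$ large enough, $h=h'-\sum_iM^-_i\pi_i$ is a histogram. Since $c_1(M_k)=0$,
\[
h'=h+\sum_iM^-_i\pi_i,\qquad h'+M_k=h+\sum_iM^+_i\pi_i .
\]
Apply~\eqref{eq:linear} to both. The change in $A$ is the \emph{main term} $\sum_i(M_k)_i(p(i)-p(0))$ plus $O(1)$ \emph{error terms} of the form $O(\eps^h_i\eps^h_{i'})$.

If $k=j$ is common, the main term is $\nabla^jp$. It is $O(\eps_jr_{j-1})$ by~\eqref{eq:nabla}, \eqref{eq:stable} and~\eqref{eq:common}. The error terms are $O(\eps_j^2)$, and $\eps_j\le r_{j-1}$. So these moves cost $O(|c_j(a)-c_j(b)|\,\eps_jr_{j-1})=O(\Phi)$ in total.

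If $k=m$ is rare, put $r=r_{J-1}$. By Newton's interpolation formula, the main term is
\begin{equation}\label{eq:newton}
p(m)-\sum_{j=0}^{J-1}\binom mj\nabla^jp
=\frac{m!}{(m-J)!}\,p[0,\dots,J-1,m]
=\sum_{j=J}^m\binom mj\nabla^jp .
\end{equation}
By Lemma~\ref{lem:plant}(b) and~\eqref{eq:common}, it is $O(E^h_mr)$. The move involves one block of size $m$, and all its other blocks have common sizes. So every error term is $O(E^h_m\eps_{J-1})=O(E^h_mr)$. As the $m$th entry runs between $a_m$ and $b_m$, the values $(h_m+1)^{-1/2}$ sum to $O(|\sqrt{a_m}-\sqrt{b_m}|)=O(|a_m-b_m|/\sqrt{n_m})$. These moves therefore cost
\begin{equation}\label{eq:first}
O(|a_m-b_m|\,E_m\,r)
\end{equation}
in total. If $J$ is not stable, this is $O(\Phi)$ by~\eqref{eq:unstable}.

So suppose that $J$ is stable. Then $\eps_j>r$ for all $j\ge J$, and hence $r_{m-1}=r$. If $m$ is not stable, then~\eqref{eq:first} is again $O(\Phi)$, by~\eqref{eq:unstable} with $j=m$. If $m$ is stable, then $\eps^h_j\le\eps^h_m\lesssim\eps_m$ for all $j\le m$. Since $d_{J-1}\lesssim r<\eps_m$, induction gives $d_j\lesssim\eps_m$ for $J-1\le j\le m$. By~\eqref{eq:nabla} and the last expression in~\eqref{eq:newton}, the main term is $O(\eps_m^2)$. So are the error terms. Together with~\eqref{eq:first}, this bounds the total cost by
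\[
O\big(|a_m-b_m|\min\{E_mr_{m-1},\eps_m^2\}\big)=O(\Phi).\qedhere
\]
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q^*$ be the maximum in the statement, attained at $(a,b)$. An algorithm for $F$ has $|A(a)-A(b)|\ge1/3$. If it makes at most $\eta q^*$ queries, where $\eta\le1$, then Theorem~\ref{thm:lower}, \eqref{eq:scaling} and $q^*\le N$ give $1/3\lesssim\eta+\sqrt\eta$. Thus $Q(F)\gtrsim q^*$.

Conversely, run Algorithm~\ref{alg} with $q=\lambda q^*$ for a large constant $\lambda$. By~\eqref{eq:scaling} and Theorem~\ref{thm:upper}, the returned set never contains two strings with different values of $F$. Output the value of $F$ on any returned string in its domain, or $0$ if there is none. This is correct with probability at least $2/3$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:count} and~\ref{cor:distinct}]
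For $q\le N$, induction gives $r_j\ge(q/N)^{1-2^{-j}}$, with equality up to constants if $s_j\asymp N$. Let $G_k=\sum_{i=1}^k(-1)^{k-i}\binom ki\be_i$. Adding $G_k$ increases $c_k$ by one and fixes every other $c_j$.

If $c_k(a)\le t$ and $c_k(b)\ge t+\Delta$, then $s_k\le c_k(b)$. Therefore
\[
\Phi_q(a,b)\ge\frac{c_k(b)-t}{\sqrt{c_k(b)}}\cdot\frac{q\,r_{k-1}}{\sqrt N}
\ge\frac{\Delta\sqrt N}{\sqrt{t+\Delta}}\Big(\frac qN\Big)^{2-2^{1-k}}.
\]
This is tight up to constants when $a_j\asymp N$ for $j<k$, $a_k=t$, $a_j=0$ for $j>k$, and $b=a+\Delta G_k$. Indeed, the terms of~\eqref{eq:phi} with $j<k$ are then $O(\Delta q^2/N^2)$. Solving for $q$ proves Corollary~\ref{cor:count}.

The number of distinct labels is $\sum_j(-1)^{j+1}c_j$. If it differs by at least $\Delta$ between $a$ and $b$, then some $c_j$ differs by at least $\Delta/B$, and $\Phi_q(a,b)\gtrsim\Delta(q/N)^{2-2^{1-B}}$. This is tight when all $a_j\asymp N$ and $b=a+\Delta G_B$, which proves Corollary~\ref{cor:distinct}.
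\end{proof}

\section{Proof of the Planting Lemma}\label{sec:plant}

It remains to prove Lemma~\ref{lem:plant}. We first fix notation and prove two lemmas about the states of the algorithm.

\paragraph{States.}
We use the standard XOR oracle, which is its own inverse, and we defer all measurements. Run the algorithm, flip the sign of the accepting subspace, and run the algorithm backwards. This is a circuit $U_TO^fU_{T-1}\cdots O^fU_0$ with $T=2q$ queries. Its amplitude from $|0\rangle$ to $|0\rangle$ is $1-2\Pr[\text{accept}]$.

Let $\psi^f_t$ be the state just before query $t$, and let $\phi^f_t$ be the state obtained by running the circuit backwards from $|0\rangle$ to just after query $t$. Thus
\[
\psi^f_{t+1}=U_tO^f\psi^f_t,\qquad\phi^f_{t-1}=U_{t-1}^\dagger O^f\phi^f_t,
\]
and $\psi_1$ and $\phi_T$ do not depend on $f$. The two recursions have the same form. Let $P_x$ project onto the states whose query position is $x$. The $P_x$ are mutually orthogonal and commute with $O^f$, and $O^fP_x$ depends on $f$ only through $f(x)$.

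Next we symmetrize. Let $\Gamma$ be the group of pairs of permutations of the positions and of the labels. Pass to the space of vector-valued functions on $\Gamma$, with the inner product averaged over $\Gamma$. In component $\sigma$, we let $\psi^f_t$, $\phi^f_t$, $O^f$ and $P_x$ stand for the original $\psi^{\sigma f}_t$, $\phi^{\sigma f}_t$, $O^{\sigma f}$ and $P_{\sigma(x)}$. All the properties above remain true. In addition, right translation by $\sigma$ is a unitary that carries $\psi^f_t,\phi^f_t,O^f,P_x$ to $\psi^{\sigma f}_t,\phi^{\sigma f}_t,O^{\sigma f},P_{\sigma(x)}$.

The amplitude of the circuit on $f$ is now $1-2A(f)$, where $A(f)$ is the value of $A$ at the histogram of $f$. Replacing the oracle one query at a time, as in the hybrid argument~\cite{BBBV}, gives
\begin{equation}\label{eq:hybrid}
A(f)-A(g)=-\frac12\sum_{t=1}^T\ip{\phi^f_t}{(O^f-O^g)\psi^g_t}.
\end{equation}

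\paragraph{Slots.}
Fix a string $f$ with histogram $h$, and two labels $y,y'$ that it does not use. In each block of size $\kappa$, designate one position as a \emph{slot}. For disjoint sets $S,S'$ of slots, the superscript $S,S'$ refers to the string obtained from $f$ by writing $y$ on $S$ and $y'$ on $S'$. Its histogram is $h+\pi_{|S|}+\pi_{|S'|}$. We omit $S'$ when it is empty.

Let $\xi$ be a linear combination of forward or backward states of such strings. Suppose that at least a quarter of the slots are overwritten in none of them. This will always be the case below. Then the following hold.
\begin{enumerate}[(S1)]
\item If the slot $x$ is overwritten in none of the strings, then $\norm{P_x\xi}\lesssim\norm\xi/\sqrt N$.
\item If $x$ lies in a planted block of size $m$ that is the same in all the strings, then $\norm{P_x\xi}\lesssim\norm\xi/\sqrt{h_m+1}$.
\end{enumerate}
To prove both, exchange the block that contains $x$ with any untouched block of $f$ of the same size, and exchange their labels. This fixes all the strings, so it fixes $\xi$. Hence $\norm{P_x\xi}=\norm{P_{x'}\xi}$ for the image $x'$ of $x$. Counting $x$ itself, there are $\Omega(N)$ such images in (S1) and at least $1+h_m/4$ in (S2). Finally, $\sum_{x'}\norm{P_{x'}\xi}^2\le\norm\xi^2$.

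We also use the fact that, for unitaries $O,O'$ and vectors $\alpha,\beta$,
\begin{equation}\label{eq:step}
\norm{O\alpha-O'\beta}^2\le\norm{\alpha-\beta}^2+4\norm\alpha\norm\beta .
\end{equation}

The first lemma lets us hide a planted block among larger blocks.

\begin{lemma}\label{lem:average}
Let $1\le m\le B$, let $S$ be a set of at most $m$ slots, and let $Z$ be a set of $\lfloor h_\kappa/2\rfloor$ slots disjoint from $S$. Choose $W$ uniformly subject to $S\subseteq W\subseteq S\cup Z$ and $|W|=m$, and put $\bar\psi^S_t=\Ex_W\psi^W_t$. Then, for all $t$,
\begin{enumerate}[(i)]
\item $\bar\psi^S_{t+1}=U_t(O^S\bar\psi^S_t+\eta_t)$, where $\norm{\eta_t}\lesssim E^h_m/T$;
\item $\norm{\bar\psi^S_t-\psi^S_t}\lesssim E^h_m$;
\item $\norm{\psi^W_t-\psi^S_t}^2\lesssim E^h_m$ for every $W$.
\end{enumerate}
Bounds (ii) and (iii) also hold for backward states, for the label $y'$ in place of $y$, and when a fixed block with the other label is planted outside $S\cup Z$.
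\end{lemma}
\begin{proof}
The oracles $O^W$ and $O^S$ differ only at positions of $W\setminus S$. So (i) holds with
\[
\eta_t=\sum_{x\in Z}\Pr[x\in W]\;\Ex\big[(O^W-O^S)P_x\psi^W_t\;\big|\;x\in W\big].
\]
The term for $x$ lies in the range of $P_x$, so the terms are orthogonal. By (S2), each has norm $O(1/(|Z|\sqrt{h_m+1}))$. Hence $\norm{\eta_t}\lesssim1/\sqrt{N(h_m+1)}$, as claimed. Summing over the queries gives (ii).

By~\eqref{eq:step}, one query increases $\norm{\psi^W_t-\psi^S_t}^2$ by at most $4\sum_{x\in W\setminus S}\norm{P_x\psi^W_t}\norm{P_x\psi^S_t}$. This is $O(E^h_m/T)$ by (S2) and (S1), which gives (iii). The same proofs apply to the variants.
\end{proof}

\begin{lemma}\label{lem:diff}
For a set $S$ of $j\le B$ slots, let $D_S\psi_t=\sum_{R\subseteq S}(-1)^{|S\setminus R|}\psi^R_t$. Then $\norm{D_S\psi_t}\lesssim d_j$ for all $t$.
\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is trivial. For $j\ge1$, choose $m\ge j$ with $E^h_m=\eps^h_j$, and choose one set $Z$ as in Lemma~\ref{lem:average}. Use this $m$ and $Z$ for all $R\subseteq S$, and define
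\[
\xi_t=\sum_{R\subseteq S}(-1)^{|S\setminus R|}\,\bar\psi^R_t,\qquad
\xi'_t=\sum_{R\subseteq S}(-1)^{|S\setminus R|}\,O^R\bar\psi^R_t .
\]
By Lemma~\ref{lem:average}, $\norm{\xi_t-D_S\psi_t}\lesssim\eps^h_j$, and $\norm{\xi_{t+1}}\le\norm{\xi'_t}+\eta$ for some $\eta\lesssim\eps^h_j/T$.

We compare $\xi'_t$ with $\xi_t$. On the orthogonal complement of the ranges of the $P_x$ with $x\in S$, all the $O^R$ agree, so the two vectors have equal norms there. For $x\in S$, write $\xi_t=\alpha-\beta$, where $\alpha$ collects the terms with $x\in R$. Then
\[
P_x\xi'_t=O^SP_x\alpha-O^\emptyset P_x\beta .
\]
Each term of $\alpha$ is, up to sign, an average of states in which $x$ lies in a planted block of size $m$. Applying (S2) to each of these states gives $\norm{P_x\alpha}\lesssim1/\sqrt{h_m+1}$. The vector $\beta$ is within $O(\eps^h_j)$ of $D_{S\setminus\{x\}}\psi_t$, and none of its strings overwrites $x$. By induction and (S1), $\norm{P_x\beta}\lesssim(d_{j-1}+\eps^h_j)/\sqrt N$. So~\eqref{eq:step} gives
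\[
\norm{\xi'_t}^2\le\norm{\xi_t}^2+\zeta\qquad\text{for some }\zeta\lesssim\eps^h_j(d_{j-1}+\eps^h_j)/T .
\]
Here $\eta$ and $\zeta$ can be chosen independently of $t$. Since $\xi_1=0$, induction on $t$ gives $\norm{\xi_{t+1}}\le\sqrt{t\zeta}+t\eta\lesssim d_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
For a slot $x$, let $H_x=-\frac12(O^{\{x\}}-O^\emptyset)P_x$. Then
\begin{equation}\label{eq:H}
|\ip\alpha{H_x\beta}|\le\norm{P_x\alpha}\norm{P_x\beta}\qquad\text{for all }\alpha,\beta .
\end{equation}

\emph{Parts (a) and (b).}
Let $W$ be a set of $m$ slots, and let $R\subsetneq W$ have size $i$. By~\eqref{eq:hybrid},
\[
p(m)-p(i)=\sum_{x\in W\setminus R}\ \sum_{t=1}^T\ip{\phi^W_t}{H_x\psi^R_t}.
\]
The inner sum is the same for all $x\in W\setminus R$. To see this, exchange the blocks of $f$ that contain two such slots, mapping slot to slot, and exchange their labels. This fixes $f$ and both planted strings. So for every $x\in W\setminus R$,
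\begin{equation}\label{eq:slope}
p[i,m]=\frac{p(m)-p(i)}{m-i}=\sum_{t=1}^T\ip{\phi^W_t}{H_x\psi^R_t}.
\end{equation}
By~\eqref{eq:H}, (S2) and (S1), it follows that $|p(m)-p(i)|\lesssim E^h_m$ for all $0\le i\le m$. Comparing both $p(i)$ and $p(0)$ with $p(m)$, for the best $m\ge i$, proves (a).

For (b), fix $x\in W$ and a set $S\subseteq W\setminus\{x\}$ of size $j$. Sum~\eqref{eq:slope} over $R\subseteq S$ with the signs $(-1)^{|S\setminus R|}$. The left side becomes the $j$th finite difference of $i\mapsto p[i,m]$ at $0$. Hence
\[
j!\;p[0,\dots,j,m]=\sum_{t=1}^T\ip{\phi^W_t}{H_xD_S\psi_t}.
\]
By~\eqref{eq:H}, (S2), (S1) and Lemma~\ref{lem:diff}, each term is $O(d_j/\sqrt{N(h_m+1)})$. This proves (b).

\emph{Part (c).}
Choose $m\ge i$ and $m'\ge i'$ with $E^h_m=\eps^h_i$ and $E^h_{m'}=\eps^h_{i'}$. For $0\le k\le m$ and $0\le k'\le m'$, put $p(k,k')=A(h+\pi_k+\pi_{k'})$ and
\[
\Lambda(k,k')=p(m,m')-p(k,m')-p(m,k')+p(k,k').
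\]
The expression in (c) equals $\Lambda(i,i')-\Lambda(i,0)-\Lambda(0,i')+\Lambda(0,0)$. So it suffices to show that $|\Lambda(k,k')|\lesssim E^h_mE^h_{m'}$.

Fix sets of slots $S\subseteq W$ of sizes $k$ and $m$, and a set $S'$ of size $k'$ disjoint from $W$. Fix a set $Z$ of $\lfloor h_\kappa/2\rfloor$ further slots. Choose $W'$ uniformly subject to $S'\subseteq W'\subseteq S'\cup Z$ and $|W'|=m'$. Put
\[
\phi'_t=\phi^{W,W'}_t-\phi^{W,S'}_t,\qquad\psi'_t=\psi^{S,W'}_t-\psi^{S,S'}_t .
\]
Apply~\eqref{eq:hybrid} to $p(m,m')-p(k,m')$ and to $p(m,k')-p(k,k')$, subtract, and average over $W'$. This gives
\[
\Lambda(k,k')=\sum_{x\in W\setminus S}\ \sum_{t=1}^T\Big(
\ip{\Ex\,\phi'_t}{H_x\psi^{S,S'}_t}
+\ip{\phi^{W,S'}_t}{H_x\,\Ex\,\psi'_t}
+\Ex\,\ip{\phi'_t}{H_x\psi'_t}\Big).
\]
In each inner product, (S2) applies to the left vector and (S1) applies to the vector on which $H_x$ acts. By~\eqref{eq:H}, the inner product is therefore at most $O(1/\sqrt{N(h_m+1)})$ times the product of the norms of these two vectors. By Lemma~\ref{lem:average}(ii), $\norm{\Ex\,\phi'_t}$ and $\norm{\Ex\,\psi'_t}$ are $O(E^h_{m'})$. By Lemma~\ref{lem:average}(iii), $\norm{\phi'_t}\norm{\psi'_t}\lesssim E^h_{m'}$. Summing over $x$ and $t$ gives $|\Lambda(k,k')|\lesssim E^h_mE^h_{m'}$.
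\end{proof}

\end{document}
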